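# Strong accessibility without finite presentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A JSJ hierarchy is obtained by decomposing a group, then decomposing its rigid vertex groups, and so on. The general theorems asserting that this process stops assume a finite presentation, or a homological substitute for one.

We prove that for cyclic splittings the process stops for every finitely generated torsion-free group. In particular, every finitely generated subgroup of a torsion-free hyperbolic group, and every limit group over a torsion-free hyperbolic group, is strongly accessible over cyclic subgroups.

&nbsp;

Accessibility theorems bound the size of a single splitting of a group. They hold for finitely presented (f.p.) groups ([Du1], [Be-Fe]) and fail for finitely generated (f.g.) ones [Du2]. Acylindrical accessibility [Se1] shows that a condition on the splitting can take the place of a finite presentation, and it leads to JSJ decompositions for large classes of f.g. groups ([Gu-Le2], chapter 9).

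Strong accessibility concerns repeated splittings. A rigid vertex group of a JSJ decomposition may split again once its edge groups are not required to be elliptic, and one asks whether this can go on forever. Delzant and Potyagailo approached the problem by counting the triangles in a presentation complex [De-Po]. Louder and Touikan corrected and developed this approach. They proved that slender JSJ hierarchies of almost f.p. groups are finite, assuming an ascending chain condition and a restriction on dihedral actions [Lo-To]. For limit groups over free groups, the first Betti number bounds the depth of the hierarchy [Se2], and the depth is at most linear in the rank [Lo].

These arguments do not cover f.g. subgroups of hyperbolic groups, which need not be f.p. [Ri]. To our knowledge, it has remained open whether such subgroups, or limit groups over hyperbolic groups, are strongly accessible.

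We prove that **a f.g. torsion-free group has no infinite strictly descending chain of subgroups in which each term is a rigid vertex group of a cyclic splitting of the previous one** (theorem 4.4). No presentation, acylindricity or chain condition is assumed. Thus, whenever the successive cyclic JSJ decompositions exist, the hierarchy that they form is finite. They do exist for torsion-free commutative transitive groups. Hence every f.g. group of this kind has a finite hierarchy over cyclic subgroups that ends in groups with no cyclic splitting (corollary 4.5).

&nbsp;

The proof starts with an infinite chain in a group $G$. After preliminaries in the first section, we use the chain in the second section to partition $G$ into malnormal subgroups, which we call *blocks*. Blocks have associated trees of cylinders, as in [Gu-Le1]. We show that no term of the chain lies in a block.

In the third section we show that any finite set of relations of $G$ already holds in a group that maps onto $G$ and has a finite hierarchy. This uses the triangle count of [De-Po] and adapts the analysis of stable pairs of triangles in [Lo-To].

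The main difficulty is to return from these approximations to $G$, since every new relation may change the hierarchy. In the fourth section we measure an approximation by the dimension of a module of cocycles with values in the algebra of affiliated operators. This dimension is an integer, so there is an optimal approximation, in the spirit of Scott's proof of coherence [Sc]. Its cocycles force certain coset graphs in $G$ to be trees, and these trees place a term of the chain in a block. Von Neumann algebras were first applied to accessibility by Linnell [Li1], and our use of cocycles follows Peterson and Thom [Pe-Th].

## §1. Cocycles and rigid chains

Trees are simplicial, actions have no inversions, and the trivial group counts as cyclic. A torsion-free virtually cyclic group is cyclic. We also use two standard facts (see [Gu-Le2]).

- Suppose that a group acting on a tree is generated by finitely many elements and finitely many elliptic subgroups. Then it acts cocompactly on a subtree. Each vertex stabilizer of this subtree is generated by finitely many elements, incident edge stabilizers and conjugates of the given subgroups.
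- Suppose that a vertex stabilizer acts on a second tree in which the incident edge stabilizers are elliptic. Then the vertices in its orbit can be blown up to copies of the second tree.

Let $G$ be a f.g. torsion-free group. Let $\mathcal N$ be its von Neumann algebra and $\mathcal U$ the algebra of affiliated operators. We need the following facts ([Lü], chapter 8; [Pe-Th]).

**(U1)** $\mathbb CG\subset\mathcal N\subset\ell^2(G)\subset\mathcal U$, and $1-g$ is invertible in $\mathcal U$ for every $g\ne1$.

**(U2)** Right $\mathcal U$-modules have a dimension that is additive in exact sequences, and $\dim\mathcal U=1$. Call a submodule of $\mathcal U^k$ *closed* if it is an intersection of kernels of $\mathcal U$-linear functionals. A closed submodule has the form $p\,\mathcal U^k$ for a projection $p\in M_k(\mathcal N)$, and its dimension is the trace of $p$. Hence dimension is strictly monotone on closed submodules, and continuous under directed intersections of them.

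**(U3)** Given countably many $\xi_i\in\mathcal U$, there are projections $q\in\mathcal N$ of trace arbitrarily close to $1$ with all $\xi_iq\in\mathcal N$.

Let $\pi:\Gamma\to G$ be a homomorphism. A *cocycle* on $\Gamma$ is a map $c:\Gamma\to\mathcal U$ with $c(ab)=c(a)+\pi(a)c(b)$. Equivalently, $a\cdot\xi=\pi(a)\xi+c(a)$ is an affine action on $\mathcal U$. Cocycles form a right $\mathcal U$-module. We say that $c$ is *trivial on* $A\le\Gamma$ if $A$ has a fixed point.

If $\pi(a)\neq1$, then $a$ has the unique fixed point $(1-\pi(a))^{-1}c(a)$. So triviality on $A$ is a set of linear conditions, and it can be checked on the 2-generated subgroups of $A$. The trivial cocycles on $A$ form a module $B(A)$, which is isomorphic to $\mathcal U$ if $\pi(A)\ne1$ and is zero otherwise.

We call $A$ *small* if it is cyclic and $\pi$ is injective on it. Every cocycle is trivial on every small subgroup.

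**Lemma 1.1.** *Let $\Gamma=\Gamma_1*_C\Gamma_2$ or $\Gamma=\Gamma_1*_C$. A cocycle on $\Gamma_1$ that is trivial on the incident edge groups extends to $\Gamma$. In the first case the extension can be chosen trivial on $\Gamma_2$.*

*Proof:* In the first case, let $\Gamma_2$ fix a point that is fixed by $C$. In the second case, let $t$ be the stable letter, and let $\xi,\xi'$ be fixed by $C$ and $tCt^{-1}$. Let $t$ act by the affine map with linear part $\pi(t)$ that takes $\xi$ to $\xi'$. ∎

**Lemma 1.2.** *Let $c$ be a cocycle on $H\le G$ for which the non-trivial elements $g_1,g_2\in H$ have different fixed points. There is a cocycle $c_0$ on $H$ such that:*

1. *the fixed points of all the non-trivial elements lie in $\ell^2(H)$;*
2. *$g_1$ and $g_2$ have different fixed points;*
3. *$c_0$ is trivial on every subgroup on which $c$ is trivial.*

*Proof:* Let $p(h)$ be the fixed point of $h\neq1$. By (U3) there is a projection $q$ with all $p(h)q\in\ell^2(G)$ and $(p(g_1)-p(g_2))q\ne0$. Let $P:\ell^2(G)\to\ell^2(H)$ be the orthogonal projection, and choose $\gamma\in G$ with $P\big((p(g_1)-p(g_2))q\gamma\big)\ne0$.

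The map $\Phi(\xi)=P(\xi q\gamma)$ is defined and $H$-equivariant on the left $\mathbb CH$-module generated by the points $p(h)$. This module contains the values of $c$. Set $c_0=\Phi\circ c$. Its fixed points are the points $\Phi(p(h))$. ∎

**Lemma 1.3** (cf. [Pe-Th]). *A cocycle with values in $\ell^2(G)$ that is trivial on a non-amenable subgroup $K\le G$ is bounded on $K$.*

*Proof:* Write $c(k)=(1-k)\xi$ with $\xi\in\mathcal U$. By non-amenability there are a finite set $S\subset K$ and a constant $\lambda$ such that $\|\eta\|_2\le\lambda\max_{s\in S}\|(1-s)\eta\|_2$ for all $\eta\in\ell^2(G)$. Apply this to $\xi q_n$, where $q_n$ is the spectral projection of $|\xi|$ for $[0,n]$. We get $\|\xi q_n\|_2\le\lambda\max_{s\in S}\|c(s)\|_2$ for all $n$. Hence $\xi\in\ell^2(G)$, and $\|c(k)\|_2\le2\|\xi\|_2$. ∎

**Definition 1.4.** An $H$-tree is *cyclic* if its edge stabilizers are cyclic. A subgroup of $H$ is a *rigid vertex group* of $H$ if it is a vertex stabilizer of some cyclic $H$-tree and is elliptic in every cyclic $H$-tree. A *rigid chain* is a sequence $G_0\supsetneq G_1\supsetneq\cdots$ in which each $G_{n+1}$ is a rigid vertex group of $G_n$.

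**Lemma 1.5.** *Let $G=G_0\supsetneq G_1\supsetneq\cdots$ be an infinite rigid chain. Every $G_n$ is f.g. and non-cyclic. For all large $n$, $G_{n+1}$ is the stabilizer of a vertex $v_{n+1}$ in a minimal $G_n$-tree $T_n$ with infinite cyclic edge stabilizers.*

*Proof:* The only rigid vertex group of a cyclic group is trivial, so no $G_n$ is cyclic. The vertex that defines $G_{n+1}$ therefore lies in every $G_n$-invariant subtree. By induction $G_n$ is f.g., and we may take $T_n$ minimal.

Let $z(H)$ be the dimension of the module of all cocycles on $H\le G$. It is finite if $H$ is f.g., and at least $1$ if $H\ne1$. By lemma 1.1, applied one edge at a time, every cocycle on $G_{n+1}$ extends to $G_n$. So $z(G_n)\ge z(G_{n+1})$.

If $T_n$ has an edge with trivial stabilizer, then $G_n=H*K$ with $G_{n+1}\le H$ and $K\ne1$. In this case $z(G_n)=z(H)+z(K)\ge z(G_{n+1})+1$. This can happen only finitely many times. ∎

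From now until theorem 4.4 we assume that an infinite rigid chain exists. We drop its first terms, so that lemma 1.5 holds for all $n$, and we rename the first remaining term $G=G_0$.

## §2. The blocks of a rigid chain

We first spread the chain equivariantly. There is one *node* $v_0$ of level $0$, and it is fixed by $G$. The nodes of level $n+1$ are the vertices of the forest $G\times_{G_n}T_n$. A node is *active* if it lies in the orbit of some $v_n$, and *terminal* otherwise.

We write $G_u$ for the stabilizer of a node $u$. For an active node $u=gv_n$, the group $G_u$ acts on the component $T_u=gT_n$ of the forest.

A *branch* is a sequence of nodes $v_0=u_0,u_1,\ldots$ with $u_{i+1}\in T_{u_i}$ that is infinite or ends at a terminal node. Let $\Omega_u$ be the set of branches through $u$.

**Definition 2.1.** A *malnormal partition* of a group is a conjugation invariant family of non-trivial self-normalizing subgroups that cover the group and have pairwise trivial intersections. A malnormal partition of $G_u$ is *adapted* if the stabilizer of each branch through $u$ lies in one of its members.

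The partition $\{G_u\}$ is adapted, and so is the common refinement of all the adapted partitions. The members of this finest adapted partition are the *blocks* of $G_u$.

Every cyclic subgroup lies in a block. If $u$ is terminal, then $G_u$ is its only block.

**Proposition 2.2.** *Let $u$ be active. Let $\Theta_u$ be the bipartite graph whose vertices are the vertices $w$ of $T_u$, and the blocks $M$ of $G_u$ that meet some $G_w$ non-trivially. Join $w$ to $M$ when $G_w\cap M\ne1$. Then:*

1. *$\Theta_u$ is a tree, and its segments of length 3 have trivial stabilizers.*
2. *$M\mapsto M\cap G_w$ is a bijection from the neighbors of $w$ to the blocks of $G_w$.*
3. *A block of $G_u$ that is not a vertex of $\Theta_u$ is infinite cyclic and acts hyperbolically on $\Theta_u$.*

*Proof:* Consider the pairs $(w,B)$ with $w\in T_u$ and $B$ a block of $G_w$. Generate an equivalence relation by setting $(w,B)\sim(w',B')$ when $w,w'$ span an edge $e$ with $G_e\le B\cap B'$. We call the equivalence classes *cylinders*.

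The group $G_e$ determines a block at each end of $e$, so backtracking can be removed from a chain of such relations. Hence a cylinder has at most one pair over each vertex, and it spans a subtree of $T_u$. Each edge of $T_u$ lies in exactly one of these subtrees. So the incidence graph $\Theta$ of vertices and cylinders is a tree.

An element $g\neq1$ that fixes $w$ and the cylinder of $(w,B)$ normalizes $B$, so it lies in $B$. Hence a non-trivial elliptic element fixes exactly one cylinder. In particular, segments of length 3 have trivial stabilizers, and the stabilizer of the axis of a hyperbolic element is infinite cyclic.

It follows that the stabilizers of the cylinders and of the axes form a malnormal partition of $G_u$. Its non-trivial intersections with $G_w$ are the blocks of $G_w$, so it is adapted.

Now let $\mathcal P$ be any adapted partition of $G_u$. It induces an adapted partition of each $G_w$, so each block of $G_w$ lies in a member of $\mathcal P$. Equivalent pairs give the same member. The stabilizer of a cylinder normalizes this member, and hence lies in it. Cyclic subgroups also lie in members of $\mathcal P$. Therefore the partition that we constructed is the finest one, and $\Theta=\Theta_u$. ∎

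By part (2), the blocks of any $G_u$ are its non-trivial intersections with the blocks of $G$. The rest of this section proves that no $G_n$ is a single block.

By a *class* we mean a commensurability class of infinite cyclic subgroups of $G$. The class of the stabilizer of an edge $e$ is denoted $[e]$. A class *fixes* a node if one of its members does, and it fixes a branch if it fixes each node of the branch.

Suppose that a class $\kappa$ fixes an active node $u$. It is *hyperbolic at $u$* if it fixes no vertex of $T_u$, and then its members have a common axis. Otherwise it is *elliptic at $u$*. In that case the vertices that it fixes span a subtree $Y(\kappa)\subset T_u$, and $[e]=\kappa$ for every edge $e$ of this subtree.

Let $P_u$ be the union of $\Omega_u$ and the set of classes that fix $u$. A *test function* at $u$ is a map $\varphi:P_u\to\{0,1\}$ such that:

- every $\xi\in\Omega_u$ has a node $x$ for which $\varphi$ is constant on $\Omega_x\cap\Omega_u$;
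- $\varphi(\kappa)=\varphi(\xi)$ whenever $\kappa$ fixes $\xi\in\Omega_u$.

A *cluster* at $u$ is a maximal subset of $P_u$ on which all the test functions are constant. A class that fixes no branch through $u$ is a cluster by itself. This applies to the classes that are hyperbolic at $u$, and we call these the *hyperbolic clusters*. A group that preserves a hyperbolic cluster preserves a line in $T_u$, so all its vertex stabilizers in $T_u$ are cyclic.

**Lemma 2.3.** *Let $A$ be a non-hyperbolic cluster at an active node $u$. Let $Y(A)\subset T_u$ be the subtree spanned by the vertices $w$ with $A\cap P_w\ne\emptyset$. For every $w\in Y(A)$, the set $A\cap P_w$ is a cluster at $w$, and it contains $[e]$ for every edge $e$ of $Y(A)$ at $w$.*

*Proof:* Test functions at $u$ restrict to test functions at $w$. Conversely, a test function $\varphi$ at $w$ extends to $u$ as follows. Give the hyperbolic classes the value $0$. Any other point of $P_u\setminus P_w$ lies beyond a unique edge $e$ at $w$, and we give it the value $\varphi([e])$. The result is a test function, since a class that fixes both $w$ and a branch beyond $e$ equals $[e]$. Hence $A\cap P_w$ is empty or is a cluster at $w$.

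It remains to show that $[e]\in A$ for each edge $e$ of $Y(A)$. Suppose not. Then each point of $A$ lies entirely on one side of $e$, and both sides occur. Given a test function $\varphi$ at $u$, keep its values on the points that lie entirely on the first side, and change all its other values to $\varphi([e])$. This is again a test function, so it is constant on $A$. Hence $\varphi(A)=\{\varphi([e])\}$ for every $\varphi$. This gives $[e]\in A$, a contradiction. ∎

Let $u$ be active. A f.g. non-cyclic subgroup $H\le G_u$ has a unique minimal invariant subtree $Y(H)\subset T_u$, which may be a vertex. It acts cocompactly on $Y(H)$ with f.g. vertex stabilizers, and its vertex stabilizers outside $Y(H)$ are cyclic.

For $L\le G$, write $L_u=L\cap G_u$. If $L$ is f.g., then every $L_u$ is f.g., and each level has only finitely many $L$-orbits of nodes $u$ with $L_u$ non-cyclic.

**Definition 2.4.** A f.g. subgroup $L\le G$ is *tame* if there is an $m$ such that, for every active node $u$ with $L_u$ non-cyclic:

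- **(T1)** every edge of $Y(L_u)$ has a non-trivial stabilizer in $L$;
- **(T2)** if $u$ has level at least $m$, then $L_u$ preserves a cluster at $u$.

Cyclic subgroups are tame. So is a f.g. subgroup $L$ that fixes a branch, because $L_u$ is cyclic for every node $u$ off that branch.

**Lemma 2.5.** *Let $L_1,L_2$ be tame.*

1. *If $L_1\cap L_2\ne1$, then $\langle L_1,L_2\rangle$ is tame.*
2. *If $L_1\cap gL_1g^{-1}\ne1$, then $\langle L_1,g\rangle$ is tame.*

*Proof:* Let $L$ be the group in question. Let $I=L/L_1\sqcup L/L_2$ in the first case, and $I=L/L_1$ in the second. The stabilizer $H^a$ of each $a\in I$ is tame.

A *net* at $u$ is a connected bipartite $L_u$-invariant graph with finitely many orbits of edges, of the following form.

- Its vertices of the first kind are elements $a\in I$ with $H^a_u$ non-cyclic.
- Its vertices of the second kind are classes with a member in $L_u$, and there is at least one such vertex.
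- For each edge $(a,\kappa)$, the class $\kappa$ has a member in $H^a_u$.

We call the edges *flags*. We construct nets, $L$-equivariantly, at all the active nodes $u$ with $L_u$ non-cyclic. Whenever the construction produces a vertex $a$ with $H_u^a$ cyclic, that vertex has only one neighbor, and we delete it.

At $v_0$, take a class represented in the given intersection, and join it to the two corresponding elements of $I$. The $L$-translates of these two flags form a connected graph.

Suppose that the net at $u$ is given. If it is a single hyperbolic class, then $L_u$ preserves a line. Since $L_u$ is non-cyclic, it acts on the line with a non-trivial kernel, so (T1) holds at $u$. All the groups $L_w$ with $w\in T_u$ are cyclic, and there is nothing to construct.

Otherwise, define the *support* of $a$ to be $Y(H^a_u)$, and the support of an elliptic class $\kappa$ to be $Y(\kappa)$. The two supports of a flag with an elliptic class intersect. The supports of all the neighbors of a hyperbolic class contain its axis. So the union $Y$ of the supports is an $L_u$-invariant subtree. Each of its edges has a non-trivial stabilizer in $L$, by (T1) for the groups $H^a$. This proves (T1) for $L$ at $u$.

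Let $w\in T_u$ be active with $L_w$ non-cyclic, so that $w\in Y$. For the net at $w$, keep the old vertices whose supports contain $w$, and the old flags between them. Add the classes $[e]$ of the edges of $Y$ at $w$. Add a *new flag* $(a,[e])$ whenever such an edge $e$ lies in the support of $a$.

To check connectivity, send each old vertex that has a support to a vertex of the new graph. If its support contains $w$, send it to itself. Otherwise send it to $[e]$, where $e$ is the first edge from $w$ towards its support. Consider two old vertices that form a flag, or whose supports share an edge.

- If neither support contains $w$, the two vertices have the same image.
- If exactly one support contains $w$, it contains the edge $e$ that leads to the other. Its vertex is then equal or adjacent to $[e]$.
- If both supports contain $w$, then the flag is kept, or the supports share an edge at $w$.

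So all the images lie in one component. Every added class is equal or adjacent to an image, and hence the new graph is connected.

There are finitely many orbits of new flags, by cocompactness. An old flag that is kept at more than one vertex $w$ is a new flag at each of them. So the new graphs have finitely many orbits of flags, and they are nets.

We turn to (T2). Fix a level from which (T2) holds for the given tame groups. For each net at this level and each of its vertices $a$, choose a cluster $A(a,u)$ that is preserved by $H^a_u$. Make these choices $L$-equivariantly.

If $a$ remains in the net at $w\in T_u$, then $H_w^a$ is non-cyclic. So $A(a,u)$ is not hyperbolic, and $w\in Y(H^a_u)\subset Y(A(a,u))$. By lemma 2.3 we may continue with the cluster $A(a,w)=A(a,u)\cap P_w$.

Call a flag $(a,\kappa)$ at $u$ *sound* if $\kappa\in A(a,u)$. New flags are sound by lemma 2.3, and sound flags remain sound. So each unsound flag comes from an unsound flag at the previous level, and it is kept at no more than one node of the next level.

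Suppose that there are unsound flags at all subsequent levels. Each level has finitely many orbits of flags, so one flag $(a,\kappa)$ at a node $u$ stays unsound along an infinite branch $\xi=(u_i)$. Then $\kappa$ fixes $\xi$, and $A=A(a,u)$ meets $P_{u_i}$ for all large $i$.

Each cluster $A\cap P_{u_i}$ contains a branch. Otherwise it would be a single class that fixes no branch through $u_i$, although it lies in all the later sets $P_{u_j}$ and so fixes $\xi$. The first property of test functions now gives $\xi\in A$, and the second gives $\kappa\in A$. This is a contradiction.

So at all large levels every flag is sound. The classes of a net at such a level lie in one cluster, and $L_u$ preserves this cluster. ∎

**Proposition 2.6.** *No $G_n$ is contained in a block of $G$.*

*Proof:* Otherwise $G_n$ is its own only block. The blocks of $G_n$ depend only on the tail of the chain, so we may assume that $n=0$.

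Call two non-trivial elements equivalent if they lie in a common tame subgroup. By lemma 2.5(1) this is an equivalence relation. Each equivalence class, together with $1$, is a subgroup, and by lemma 2.5(2) this subgroup is self-normalizing. We obtain an adapted partition of $G$, which must be $\{G\}$. Since $G$ is f.g., lemma 2.5(1) shows that $G$ is tame.

Hence, for large $m$, the group $G_m$ preserves a cluster $A$ at $v_m$. It is not hyperbolic, because $G_{m+1}$ is non-cyclic. By minimality $Y(A)=T_m$. By lemma 2.3, the classes of all the edges at $v_{m+1}$ lie in one $G_{m+1}$-invariant cluster at $v_{m+1}$. This cluster is not hyperbolic, because $G_{m+2}$ is non-cyclic.

So the stabilizers of the edges at $v_{m+1}$ are elliptic in $T_{m+1}$. Blowing up $v_{m+1}$ to $T_{m+1}$ gives a cyclic $G_m$-tree in which $G_{m+1}$ is not elliptic. This contradicts rigidity. ∎

## §3. Approximations with finite hierarchies

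**Definition 3.1.** A *model* is a group $\Gamma$ with a homomorphism $\pi:\Gamma\to G$ and a family $\mathcal A$ of subgroups. The family is closed under conjugation and under taking subgroups, it contains all the small subgroups, and each of its members is mapped into a block of $G$. A subgroup of $\Gamma$ is a model, with the members of $\mathcal A$ that it contains.

A model has *height $0$* if $\Gamma\in\mathcal A$. It has *height at most $h+1$* if it acts on a tree so that:

1. the edge stabilizers belong to $\mathcal A$;
2. every member of $\mathcal A$ is small or elliptic;
3. the vertex stabilizers have height at most $h$.

A subgroup of a model of finite height has finite height.

**Definition 3.2.** A *complex* at an active node $u$ is a connected $G_u$-invariant simplicial complex $X$ of dimension at most 2. Its vertices are blocks of $G_u$, and it has finitely many orbits of simplices.

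A *lift* of $X$ is a model $\Gamma$ with $\pi(\Gamma)=G_u$, together with a $\Gamma$-complex $\hat X$ and an equivariant covering $\hat X\to X$. We require that $\ker\pi$ act simply transitively on the fibers, and that the vertex stabilizers of $\hat X$ belong to $\mathcal A$. The complex $\hat X$ may be disconnected.

In a lift, the stabilizer of a vertex of $\hat X$ is mapped isomorphically onto the corresponding block. Also, $G_u$ acts freely on the edges and on the triangles of $X$, since distinct blocks intersect trivially and there is no torsion.

We are going to prove that every complex has a lift of finite height, by pushing the complex down the chain.

We view each block of $G_u$ as a vertex or an end of $\Theta_u$. For the blocks that are not vertices, we choose one end of the axis, $G$-equivariantly. Distinct blocks give distinct points, since stabilizers of ends are cyclic.

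For a node $w\in T_u$, let $\rho_w(M)$ be the block of $G_w$ that corresponds to the direction of $M$ from $w$ (proposition 2.2(2)). The *center* of a triangle is the median of its three vertices in $\Theta_u$. The map $\rho_w$ is injective on a triangle exactly when its center is $w$. Terminal nodes are leaves of $\Theta_u$, so a center is a block or an active node.

Let $X$ be a complex at $u$. For an active $w\in T_u$, let $X_w$ be the simplicial image $\rho_w(X)$. It is connected and $G_w$-invariant, and it has no more orbits of triangles than $X$. It has finitely many orbits of edges, because the geodesic of an edge of $X$ is the union of a finite segment and at most two periodic rays. So $X_w$ is a complex at $w$.

**Lemma 3.3.** *If $X_w$ has a lift of finite height, then so does $X$.*

*Proof:* Let $\Gamma'$ and $\hat X_w$ be the given lift. Let $Y\subset\Theta_u$ be the convex hull of the vertices of $X$. By proposition 2.6, $X$ has more than one vertex, and $w$ is the only vertex of $\Theta_u$ fixed by $G_w$. So $Y$ is an invariant subtree that contains $w$. The nodes in $Y$ are the translates of $w$, and the neighbors of $w$ in $Y$ correspond to the vertices of $X_w$.

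In the graph of groups $Y/G_u$, replace the vertex group $G_w$ by $\Gamma'$. Embed each incident edge group as the stabilizer of a corresponding vertex of $\hat X_w$. Let $\Gamma$ be the fundamental group, $\hat Y$ its Bass-Serre tree, and $\pi:\Gamma\to G_u$ the natural epimorphism.

Then $\hat Y/\ker\pi=Y$, and $\ker\pi$ acts simply transitively on the lifts of each edge and of each block vertex. The map $\hat Y\to Y$ is a local isomorphism at the block vertices. At a lift of $w$, the map on neighbors is the map on vertices given by $\hat X_w\to X_w$.

Call a reduced path in $Y$ or in $\hat Y$ *legal* if it turns at each node along an edge of the corresponding copy of $X_w$ or $\hat X_w$. A legal path in $Y$ has a unique legal lift through any given lift of one of its edges. The geodesics of the edges of $X$ are legal. By periodicity, so are the axes of the hyperbolic vertices of $X$.

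Let the vertices of $\hat X$ be the lifts of the elliptic vertices of $X$, and the legal lifts of the axes of its hyperbolic vertices. Let the edges be the legal lifts of the geodesics of the edges of $X$. Such an edge has well defined endpoints, since a legal lift of a ray in an axis extends uniquely to a legal lift of the axis.

The tripod of a triangle of $X$ also lifts. At a block center we use the local isomorphism. At a center that is a node, the three directions span a triangle in a copy of $X_w$, and we lift that triangle. These lifted tripods are the triangles of $\hat X$. The kernel of $\pi$ acts simply transitively on the lifts of each simplex, so $\hat X\to X$ is a covering.

Let $\mathcal A$ consist of the small subgroups, the subgroups of the stabilizers of the block vertices of $\hat Y$, and the conjugates of the members of the family of $\Gamma'$. The family induced on $\Gamma'$ is its original one, since the stabilizers of the incident edges already belong to it. So the action on $\hat Y$ shows that $\Gamma$ has finite height. A vertex stabilizer of $\hat X$ is small or fixes a block vertex, so it belongs to $\mathcal A$. ∎

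Now start with a complex at $v_0$, and apply the maps $\rho_w$ repeatedly. This gives a complex $X_u$ at every active node. The number of orbits of triangles is eventually constant. From that level on, the center of every triangle is a node, and projection to the center is a bijection from the triangles of one level to those of the next. We identify triangles, and their sides and corners, through these bijections. Each triangle then determines an infinite branch.

At such a level $n$, say that a side of a triangle $t$ is *bonded* to a side of a triangle $t'$ if the two sides are the same edge, and $t,t'$ determine the same branch. These correspond to the stable pairs of [Lo-To].

Being bonded is an invariant equivalence relation, and bonded sides stay bonded at the next level. The group $G$ acts freely on the equivalence classes, with finitely many orbits. The number of orbits is eventually constant, and a surjection between free $G$-sets with the same finite number of orbits is a bijection. So the relation itself is eventually independent of $n$. We call the levels from that point on *stable*.

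We identify the edges in the link of a vertex with the triangles at that vertex.

**Lemma 3.4.** *Let $u$ be an active node at a stable level, and let $x$ be a vertex of $X_u$.*

1. *The triangles of an embedded cycle in the link of $x$ determine the same branch.*
2. *Suppose that a component of the link of $x$ has a non-cyclic stabilizer $H$ in the block $x$. Then $H$ preserves a connected subgraph of this component, with at least one edge, whose triangles determine the same branch.*

*Proof:* (1) Consider more generally a cyclic sequence of at least two triangles $t_i=(x,y_i,y_{i+1})$. Let $w$ be the point closest to $x$ in the convex hull of the points $y_i$. The $y_i$ do not all lie in one direction from $w$, so at least two of the $t_i$ have center $w$. In particular, $w$ is a node.

Each of the other triangles has $\rho_w(y_i)=\rho_w(y_{i+1})$. So the triangles with center $w$ form a cyclic sequence of the same kind in $X_w$.

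Start from the embedded cycle and repeat this step. The subsequence is eventually constant. Its triangles then determine one branch, and the outgoing side of each is bonded to the incoming side of the next. By stability, these sides are already equal in $X_u$. Since the original cycle is embedded, no triangle was dropped.

(2) Since $H$ is non-cyclic, $x$ is a vertex of $\Theta_u$. No triangle has center $x$, so all the vertices of the given component lie beyond one neighbor $w$ of $x$. This neighbor is an active node, and $H$ fixes it.

The map $\rho_w$ takes the component onto a connected $H$-invariant subgraph of the link of $\rho_w(x)$. This subgraph is not a single vertex, since $H$ fixes no edge of $X_w$. Its edges are the triangles of the component that have center $w$.

Repeating this step gives a descending sequence of non-empty $H$-invariant sets of triangles. There are finitely many $H$-orbits, so the sequence is eventually a constant set $\Sigma$. The triangles of $\Sigma$ determine one branch, and any two of them are connected within $\Sigma$ through bonded sides at the given corner. By stability, $\Sigma$ is already connected in the link of $x$. ∎

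**Theorem 3.5.** *Every complex at $v_0$ has a lift of finite height.*

*Proof:* By lemma 3.3 it suffices to lift $X_u$ for an active node $u$ at a stable level. Let $\hat X$ be its universal cover. Let $\Gamma$ be the extension of $G_u$ by $\pi_1(X_u)$ that acts on $\hat X$.

Generate an equivalence relation on the triangles of $\hat X$ by relating two triangles that share an edge and determine the same branch. Call the equivalence classes *patches*. The stabilizer of a patch is mapped into the stabilizer of a branch, and hence into a block. Let $\mathcal A$ consist of the small subgroups, and the subgroups of the stabilizers of vertices and of patches.

Let $S$ be the bipartite graph whose vertices are the vertices of $\hat X$ and the components $C$ of $\hat X\setminus\hat X^{(0)}$. It has one edge for each component of the link of a vertex. Complete each $C$ by coning off separately the link components that it contains. Then $\hat X$ is homotopy equivalent to a graph of spaces over $S$, in which the edge spaces are points and the vertex spaces are points and the completed components.

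By van Kampen's theorem, $S$ is a tree and the completed components are simply connected. So $\pi_1(C)$ is normally generated by embedded cycles in links. The edge stabilizers of $S$ belong to $\mathcal A$, and every member of $\mathcal A$ is small or elliptic in $S$. It remains to bound the height of the stabilizer $\Gamma_C$ of a component $C$.

The space $C$ is homotopy equivalent to the incidence graph of its open edges and triangles. Map this graph to the incidence graph $D_C$ of its edges and patches. The map is onto on fundamental groups, since patches are connected through edges. By lemma 3.4(1), it takes each embedded link cycle into the star of one patch. Hence $D_C$ is a tree.

The group $\Gamma_C$ acts on $D_C$ with trivial edge stabilizers, and its vertex stabilizers belong to $\mathcal A$. A member of $\mathcal A$ that lies in $\Gamma_C$ is small, or preserves a patch of $C$, or fixes an edge of $S$ at $C$. In the last case it embeds in a block and preserves a link component. By lemma 3.4(2), it is then small or preserves a patch of $C$. So $\Gamma_C$ has height at most 1, and $\Gamma$ has height at most 2. ∎

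## §4. From an optimal approximation to strong accessibility

For a model $\Gamma$, let $Z(\Gamma)$ be the module of the cocycles that are trivial on all the members of $\mathcal A$. A cocycle on a subgroup $V\le G$ is *admissible* if it is trivial on $V\cap M$ for every block $M$ of $G$. Admissible cocycles on $\pi(\Gamma)$ pull back to elements of $Z(\Gamma)$.

**Lemma 4.1.** *A f.g. model $\Gamma$ of finite height has a finite hierarchy of one-edge splittings over members of $\mathcal A$, whose terminal groups belong to $\mathcal A$. In each splitting, every member of $\mathcal A$ that lies in the group being split is small or elliptic. For each group $\Delta$ in the hierarchy, the restriction $Z(\Gamma)\to Z(\Delta)$ is onto, and $\dim Z(\Delta)$ is an integer.*

*Proof:* Consider more generally a model generated by finitely many elements and finitely many members of $\mathcal A$. If its height is positive, it acts cocompactly and without a fixed point on a minimal subtree of a tree that realizes its height. Collapse all the edge orbits but one. The vertex groups of the resulting splitting have the same generation property. They act on the collapsed subtrees, which have fewer orbits of edges. Induction on the height, and then on the number of edge orbits, gives the hierarchy.

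Let $\Delta=\Delta_1*_C\Delta_2$ or $\Delta=\Delta_1*_C$ be one of the splittings. A cocycle on $\Delta$ lies in $Z(\Delta)$ exactly when its restrictions lie in the modules $Z(\Delta_i)$. So $Z(\Delta)\to Z(\Delta_1)$ is onto, by lemma 1.1.

For an amalgam, the kernel of this map is the kernel of the surjection $Z(\Delta_2)\to B(C)$. For an HNN extension, the kernel is $\mathcal U$ if $\pi(C)=1$, and zero otherwise. For a terminal group, $Z(\Delta)=B(\Delta)$. Additivity of dimension now gives integrality. ∎

**Proposition 4.2.** *There is a f.g. model $\Gamma$ of finite height with $\pi(\Gamma)=G$, such that every element of $Z(\Gamma)$ is the pullback of an admissible cocycle on $G$.*

*Proof:* Let $F$ be a free group with basis $s_1,\ldots,s_k$ that maps onto $G$. Identify the cocycles on $F$ with $\mathcal U^k$.

Let $\mathcal S$ be a finite set of f.g. subgroups of $F$, each of which is mapped into a block. Let $Z_{\mathcal S}\subset\mathcal U^k$ be the closed submodule of the cocycles that are trivial on the members of $\mathcal S$. The intersection $Z_\infty$ of all the modules $Z_{\mathcal S}$ consists of the pullbacks of the admissible cocycles on $G$. Indeed, triviality on a subgroup with trivial image means vanishing on it.

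By (U2), we can choose $\mathcal S$ with
$$\dim Z_{\mathcal S}<\lfloor\dim Z_\infty\rfloor+1.$$

We build a complex inside the 2-skeleton of the full simplex on the blocks of $G$, which is simply connected. Fix a block $M_0$, and edge paths from $M_0$ to the vertices $s_iM_0$. By concatenating translates, every $a\in F$ gives a path $\gamma_a$ from $M_0$ to $aM_0$.

For each $A\in\mathcal S$, choose a path $\delta_A$ from $M_0$ to a block that contains the image of $A$. For each $a$ in a finite generating set of $A$, fill the loop $\delta_A^{-1}\gamma_a(a\delta_A)$ with finitely many triangles. The translates of these paths and triangles form a complex $X$ at $v_0$.

By theorem 3.5, $X$ has a lift $\hat X$ with a model of finite height. Fix a lift $\hat M_0$ of $M_0$. Map $s_i$ to the element of the model that has the same image in $G$ and takes $\hat M_0$ to the endpoint of the lift of $\gamma_{s_i}$. The filled loops lift to loops, so each $A\in\mathcal S$ fixes the endpoint of the lift of $\delta_A$. Hence its image belongs to $\mathcal A$.

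Let $\Gamma$ be the image of $F$ in the model. Then $Z(\Gamma)$ is a closed submodule of $\mathcal U^k$, and
$$Z_\infty\subset Z(\Gamma)\subset Z_{\mathcal S}.$$
Its dimension is an integer by lemma 4.1, so it equals $\dim Z_\infty$. By (U2), $Z(\Gamma)=Z_\infty$. ∎

Fix this model and its hierarchy. A *piece of depth $i$* is a conjugate of the image in $G$ of a group at depth $i$ in the hierarchy. Terminal pieces lie in blocks.

By lemma 4.1 and proposition 4.2, for each group $\Delta$ in the hierarchy, $Z(\Delta)$ consists exactly of the pullbacks of the admissible cocycles on $\pi(\Delta)$. The next proposition converts this into actions on trees. It relies on the independence of distinct cosets in $\ell^2(G)$, a device familiar from [Li2].

For an admissible cocycle $c$ on $V$, and a block $M$ with $V\cap M\ne1$, let $p_c(M)$ be the fixed point of $V\cap M$.

**Proposition 4.3.** *Let $V$ be a piece of depth $i$.*

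1. *If distinct blocks $M,M'$ meet $V$ non-trivially, then $p_c(M)\ne p_c(M')$ for some admissible cocycle $c$ on $V$.*
2. *If $V$ is not terminal, it acts on a tree $\Theta(V)$ with the following properties. Each edge stabilizer lies in a block. Each vertex stabilizer lies in a block or is a piece of depth $i+1$. Each non-cyclic subgroup of $V$ that lies in a block is elliptic.*

*Proof:* We argue upwards from the terminal pieces, for which there is nothing to prove. Let $V=\pi(\Delta)$, where $\Delta$ splits over $C$. Let $S$ be the Bass-Serre tree, $N=\Delta\cap\ker\pi$, and $\Lambda=S/N$. The group $V$ acts on the connected graph $\Lambda$. Its vertex stabilizers $V_w$ are pieces of depth $i+1$, and their admissible cocycles extend to admissible cocycles on $V$.

We construct a tree $\Theta(V)$ with stabilizers as in (2), in which segments of length 3 have trivial stabilizers, and which has the following property.

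> $(*)$ For every hyperbolic $g\in V$, some admissible cocycle on $V$ with values in $\ell^2(G)$ is unbounded on $\langle g\rangle$.

Suppose first that $\pi(C)=1$. Then $V$ acts simply transitively on the edges of $\Lambda$, so we may identify the 1-chains of $\Lambda$ with $\mathbb ZV$. Fix $x\in S$, and let $c(a)$ be the image in $\mathbb ZV$ of the path $[x,ax]$.

This cocycle is trivial on the elliptic subgroups, so it lies in $Z(\Delta)$. Therefore it vanishes on $N$. Every loop at the image of $x$ is homotopic to the image of some $[x,ax]$ with $a\in N$, so $\Lambda$ is a tree. Set $\Theta(V)=\Lambda$. The number $\|c(g)\|_2^2$ is the displacement of the image of $x$ under $g$, and this gives $(*)$.

Suppose now that $\pi(C)\ne1$. Let $\Theta(V)$ be the bipartite graph on the vertices $w$ of $\Lambda$ and the blocks that meet some $V_w$ non-trivially. Join $w$ to $M$ when $V_w\cap M\neq1$. This graph is connected, because each edge stabilizer of $\Lambda$ is a non-trivial subgroup of a block. The stabilizer of the vertex $M$ is $V\cap M$.

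Take a path $M,w,M'$ with $M\ne M'$. By part (1) for $V_w$ and lemma 1.2, there is an admissible cocycle on $V_w$ for which the points $p_c(\cdot)$ lie in $\ell^2(V_w)$, and $p_c(M)\ne p_c(M')$. By lemma 1.1 it extends to an admissible cocycle $c$ on $V$ that is trivial on the vertex groups of the other orbit, if there is one. For every path $M_1,w',M_2$, equivariance gives
$$p_c(M_2)-p_c(M_1)\in\ell^2(hV_w)\quad\text{if }w'=hw,$$
and the difference is zero if $w'$ is not in the orbit of $w$. Thus the differences at distinct vertices $w'$ have disjoint supports.

If $M,w,M'$ were part of an embedded cycle, the differences along the cycle would sum to zero, while the difference at $w$ is not zero. This is impossible, so $\Theta(V)$ is a tree. A segment of length 3 contains two blocks, so its stabilizer is trivial.

Let $g$ be hyperbolic, and choose $M,w,M'$ along its axis in the positive direction. The cocycle $c'(h)=h\cdot p_c(M)-p_c(M)$ differs from $c$ by a trivial cocycle, so it is admissible. Its value at $h$ is the sum of the differences along $[M,hM]$. So it has values in $\ell^2(G)$, and
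$$\|c'(g^n)\|_2^2\ \ge\ n\,\|p_c(M')-p_c(M)\|_2^2 .$$
This proves $(*)$.

In both cases, let $K\le V$ be a non-cyclic subgroup on which all the admissible cocycles of $V$ are trivial. We claim that $K$ is elliptic. Since rays have trivial stabilizers and there is no torsion, $K$ cannot fix an end or preserve a line. So if $K$ is not elliptic, it contains a non-abelian free group and a hyperbolic element. Then $(*)$ contradicts lemma 1.3. The claim applies to the non-cyclic subgroups of $V$ that lie in blocks, and this completes the proof of (2).

For (1), take non-trivial $g\in V\cap M$ and $g'\in V\cap M'$. Suppose that $p_c(M)=p_c(M')$ for every admissible $c$. The group $K=\langle g,g'\rangle$ lies in no block, so it is non-cyclic. By the claim, it lies in some $V_w$. Since the admissible cocycles on $V_w$ extend to $V$, this contradicts (1) for $V_w$. ∎

**Theorem 4.4.** *Let $G$ be a finitely generated torsion-free group. There is no infinite sequence $G=G_0\supsetneq G_1\supsetneq\cdots$ in which each $G_{n+1}$ is a rigid vertex group of $G_n$.*

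*Proof:* Suppose that there is one, and keep the notation above. We construct $G_i$-trees $S_i$ in which every edge stabilizer lies in a block, and every vertex stabilizer lies in a block or in a piece of depth $i$. Let $S_0$ be a point.

Given $S_i$, collapse all its edges that have non-cyclic stabilizers. The result is a cyclic $G_i$-tree, in which $G_{i+1}$ fixes a vertex. Let $S_i'\subset S_i$ be the subtree that was collapsed to this vertex, and let $H\supset G_{i+1}$ be its stabilizer in $G_i$. The edge stabilizers of the $H$-tree $S'_i$ are non-cyclic subgroups of blocks.

If a vertex stabilizer of $S_i'$ does not lie in a block, it lies in a non-terminal piece $V$ of depth $i$, and so it acts on $\Theta(V)$. By proposition 4.3(2), the incident edge stabilizers are elliptic there. Blow up each such orbit of vertices, and restrict the action from $H$ to $G_{i+1}$. This gives $S_{i+1}$.

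Let $d$ be the depth of the hierarchy of the model. Every vertex stabilizer of $S_d'$ lies in a block. The stabilizers of adjacent vertices intersect non-trivially, so they all lie in the same block $M$. If $S'_d$ is a point, then $G_{d+1}\le M$. Otherwise $M$ is uniquely determined by $S'_d$, so $G_{d+1}$ normalizes it, and again $G_{d+1}\le M$. This contradicts proposition 2.6. ∎

Recall that a group is *commutative transitive* if the centralizers of its non-trivial elements are abelian.

**Corollary 4.5.** *Every f.g. torsion-free commutative transitive group has a finite hierarchy over cyclic subgroups, whose terminal groups do not split over any cyclic subgroup. This applies to:*

1. *f.g. subgroups of torsion-free hyperbolic groups;*
2. *limit groups over torsion-free hyperbolic groups;*
3. *f.g. torsion-free subgroups of $PSL_2(\mathbb C)$, discrete or not.*

*Proof:* We use the following theorem of Guirardel and Levitt ([Gu-Le2], chapter 9). A f.g. torsion-free, commutative transitive, freely indecomposable group has a JSJ decomposition over cyclic subgroups. Each of its vertex groups is elliptic in all the cyclic splittings, or is the fundamental group of a compact surface.

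Take a Grushko decomposition of the given group, and refine it by these JSJ decompositions of its non-cyclic factors. Each vertex group is f.g., and it is a free group, a surface group, or a rigid vertex group. Free groups and torsion-free surface groups have finite cyclic hierarchies that end in trivial groups. A rigid vertex group that equals the whole group has no cyclic splitting.

Repeat the construction with the rigid vertex groups that are proper subgroups. Every step produces finitely many groups. So the process terminates, by theorem 4.4 and König's lemma. ∎

The absence of torsion is used throughout, both for the uniqueness of fixed points in $\mathcal U$ and for the freeness of the actions on edges. The restriction to cyclic edge groups is built into the definition of clusters. We leave the following extensions open.

**Question 1.** Does theorem 4.4 hold for splittings over virtually cyclic subgroups of f.g. groups with a bound on the orders of their finite subgroups?

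**Question 2.** Does theorem 4.4 hold for splittings over f.g. abelian subgroups?
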